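\documentclass[11pt]{article}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\la}{\langle}\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}\newcommand{\gs}{\gtrsim}
\newcommand{\E}{\mathcal E}\newcommand{\HH}{\mathbf H}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\title{Global rough solutions of the 2d Zakharov system\\ below the ground state mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that radial solutions of the two-dimensional Zakharov system with data in $L^2\times H^{-1/2}\times H^{-3/2}$ are global if the Schr\"odinger mass is less than that of the ground state. The wave data may be arbitrarily large. Without symmetry the same holds if the Schr\"odinger datum lies in $H^{1/4}$. In particular, below the ground state mass the system is globally well-posed in $H^{1/4}\times L^2\times H^{-1}$, the roughest space with $L^2$ wave data in which the flow can be smooth.
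\end{abstract}

\section{Introduction and main result}

This paper concerns the lifespan of rough solutions to the Zakharov system \cite{Z}
\begin{equation}\label{zs}
i\partial_tu+\Delta u=nu,\qquad \partial_t^2n-\Delta n=\Delta|u|^2,\qquad (u,n,\partial_tn)|_{t=0}=(u_0,n_0,n_1),
\end{equation}
for a complex function $u$ and a real function $n$ on $\R\times\R^2$. The data belong to
\[
\HH^{k,\ell}=H^k(\R^2)\times H^\ell(\R^2)\times H^{\ell-1}(\R^2).
\]
Bejenaru--Herr--Holmer--Tataru \cite[Theorem 1.1]{BHHT} proved that \eqref{zs} is locally well-posed in $\HH^{0,-1/2}$. For data of norm at most $R$ with $\|u_0\|_{L^2}\le r$, their solution lives for a time $\gs\min\{\la R\ra^{-2}r^{-2},1\}$. Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$. For $r>\|Q\|_{L^2}$ the power $R^{-2}$ is optimal \cite[Theorem 1.2]{BHHT}. Our main result addresses the range $r<\|Q\|_{L^2}$.

\begin{theorem}\label{main}
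Let $(u_0,n_0,n_1)\in\HH^{0,-1/2}$ and $\|u_0\|_{L^2}<\|Q\|_{L^2}$. Assume one of the following:
\begin{itemize}
\item[\rm(R)] $u_0,n_0,n_1$ are radial;
\item[\rm(G)] $u_0\in H^{1/4}$.
\end{itemize}
Then the local solution of \eqref{zs} extends to all times, and $(u,n,\partial_tn)\in C(\R;\HH^{0,-1/2})$.
\end{theorem}

Additional regularity is propagated in the region
\[
\mathcal R=\{(k,\ell):\ \ell\ge-\tfrac12,\ \ 2k\ge\ell+\tfrac12,\ \ \ell<k<\ell+1\}.
\]

\begin{theorem}\label{cor}
Let $(k,\ell)\in\mathcal R$. Under the condition $\|u_0\|_{L^2}<\|Q\|_{L^2}$, the system \eqref{zs} is globally well-posed in the radial subspace of $\HH^{k,\ell}$. If $k\ge\frac14$, which is automatic for $\ell\ge0$, it is globally well-posed in $\HH^{k,\ell}$ under the same condition.
\end{theorem}

\begin{remark}
The constant $\|Q\|_{L^2}$ cannot be increased: the blow-up solutions of Glangetas--Merle \cite{GM} satisfy both (R) and (G), and their mass can be arbitrarily close to that of $Q$. The flow is not $C^2$ if $\ell<-\frac12$ or $2k<\ell+\frac12$ \cite[Theorem 1.3]{BHHT}. In this sense the lower bound $k\ge\frac14$ is optimal for $\ell=0$.
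\end{remark}

\begin{remark}
We do not know whether Theorem \ref{main} holds without (R) or (G). Non-radial data with $0\le k<\frac14$ remain untreated, as does the case $\|u_0\|_{L^2}=\|Q\|_{L^2}$.
\end{remark}

For the local theory of \eqref{zs} see also \cite{BC,GTV,CW,Sa}. Global existence in the energy space $\HH^{1,0}$ is due to Glangetas--Merle \cite{GM} and Bourgain--Colliander \cite{BC}. Results below the energy space have been obtained by the $I$-method \cite{CKSTT}. For $\ell=0$, Fang--Pecher--Zhong \cite{FPZ} reached $k>\frac34$, Pecher \cite{P} reached $k>\frac23$, and Kishimoto \cite{K} reached $k>\frac9{14}$. The last two papers also admit some $\ell\in(-\frac12,0)$, at the price of a larger $k$. On the torus, Wang \cite{W} recently obtained global well-posedness for $k>\frac12$, $\ell=0$, and small blow-up solutions for $k<\frac12$. Thus Theorem \ref{cor} has no periodic analogue.

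In one dimension, global well-posedness in $\HH^{0,-1/2}$ follows from mass conservation \cite{CHT}. In two dimensions the energy has to be used although it is infinite. The same difficulty arises for the focusing cubic Schr\"odinger equation, the subsonic limit of \eqref{zs}. There, $L^2$ data below the ground state were treated by Killip--Tao--Visan \cite{KTV} in the radial case and by Dodson \cite{D} in general.

We replace the Schr\"odinger part $\la Hu,u\ra$ of the energy, where $H=-\Delta+n$, by $\la f(H)u,u\ra$. Here $f(\tau)=\tau$ up to a threshold $\sim K^2$. The term of first order in $n$ is the divided-difference correction used in \cite{FPZ,P}, but we do not expand in $n$. The proof has three ingredients.
\begin{enumerate}
\item The increment of the modified energy is a trilinear form whose multiplier acts on the \emph{temporal} frequencies of $u$.
\item The high temporal frequencies of $u$ obey linear estimates on intervals much longer than the local existence time. This is in the spirit of the long-time Strichartz estimates of \cite{D} and of the frequency dependent time scales of \cite{IKT}.
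\item For radial solutions these estimates lose only a logarithm. The loss is recovered, for every $L^2$ datum, by taking $K$ from a suitable sequence.
\end{enumerate}

Section \ref{s:not} fixes notation and records what we need from \cite{BHHT}. Section \ref{s:red} introduces the modified energy and states its almost conservation. Section \ref{s:mult} treats the resonant interactions. Section \ref{s:proof} contains the long-time estimates and completes the proofs.

\section{Notation and function spaces}\label{s:not}

The letters $K,L,M,N$ denote dyadic numbers. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and the inner product of $L^2(\R^2)$, and $\|\cdot\|_{p,q}$ for the norm of $L^p_tL^q_x(\R\times\R^2)$. The operators $D=|\nabla|$ and $D_t=i\partial_t$ have symbols $|\xi|$ and $\tau$. Fix an even function $\chi\in C_0^\infty((-2,2);[0,1])$ with $\chi=1$ on $[-1,1]$, and put
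\[
P_{\le M}=\chi(D/M),\qquad \Pi_{\le N}=\chi(D_t/N^2).
\]
Let $P_M=P_{\le M}-P_{\le M/2}$ for $M\ge 2$, $P_1=P_{\le1}$ and $P_{>M}=1-P_{\le M}$. The operators $\Pi_N$, $\Pi_{>N}$ are defined in the same way.

For $\delta\ge1$ and a wave speed $c\in[0,1]$ we use the norms
\[
\|w\|_{X^{k,b}_\delta}=\big\|\la\xi\ra^k(\delta+|\tau-|\xi|^2|)^b\hat w\big\|_{L^2},\qquad
\|v\|_{Y^{\ell,b}_{c,\delta}}=\big\|\la\xi\ra^\ell(\delta+|\tau-c|\xi||)^b\hat v\big\|_{L^2},
\]
and omit $\delta$ if it equals $1$. We also need
\[
\|w\|_{S_L}^2=\sum_J\|w\|^2_{L^4_xL^2_t(J)},\qquad J=[j/L,(j+1)/L],\quad j\in\mathbb Z.
\]
The dual norm $S_L^*$ has $4/3$ in place of $4$. Translations, and hence the smooth projections above, are uniformly bounded on these spaces. With $J$ we associate $\phi_J(t)=\phi(Lt-j)$, where $\hat\phi\in C_0^\infty$ and $|\phi|\ge1$ on $[0,1]$.

\begin{lemma}\label{l:bhht}
The following estimates hold uniformly in $c\in[0,1]$. If $\frac5{12}<b\le\frac12$ and $\delta\ge1$, then
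\begin{equation}\label{tri}
\Big|\iint vw_1\bar w_2\Big|\ls\delta^{\frac54-3b}\|D^{-1/2}v\|_{Y^{0,b}_{c,\delta}}\|w_1\|_{X^{0,b}_\delta}\|w_2\|_{X^{0,b}_\delta}.
\end{equation}
If $(k,\ell)\in\mathcal R$ and $b=\frac12-\varepsilon$ with $\varepsilon>0$ small, then
\begin{equation}\label{bil}
\begin{split}
\|(\operatorname{Re}v)w\|_{X^{k,-b}}&\ls\|v\|_{Y^{\ell,b}_c}\|w\|_{X^{k,b}},\\
\|D(w_1\bar w_2)\|_{Y^{\ell,-b}_c}&\ls\|w_1\|_{X^{k,b}}\|w_2\|_{X^{k,b}}.
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
For $c=1$, \cite[Proposition 4.2]{BHHT} bounds the integral by the Bourgain norms with Sobolev indices $-\frac12,0,0$, modulation index $\frac5{12}$, and $\ell^1$ summation over dyadic modulations. Cauchy--Schwarz in the modulations gives \eqref{tri}. The substitution $(t,x)\mapsto(t/c^2,x/c)$ turns \eqref{tri} with parameters $(c,\delta)$ into \eqref{tri} with parameters $(1,\delta/c^2)$ and the same constant. The case $c=0$ is obtained as a limit.

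For \eqref{bil} we dualize and localize $w_1,w_2$ to dyadic frequencies $N_1,N_2$. If $N_1\sim N_2$, only wave frequencies $\ls N_1$ contribute. Those below $1$ are estimated by $\|v\|_{2,\infty}\|w_1\|_{4,2}\|w_2\|_{4,2}$, and the others by \eqref{tri}. We can sum by Cauchy--Schwarz because $0\le\ell+\frac12\le2k$.

Otherwise the wave frequency is $\sim N=\max\{N_1,N_2\}$, and the largest of the three modulations $L_0,L_1,L_2$ is $\gs N^2$. The product of the other two factors, normalized in $L^2$, has $L^2$ norm $\ls(L_{\min}L_{\rm med})^{1/2}$. This is \cite[Proposition 4.3]{BHHT}, whose proof is the same for all $c\in[0,1]$. Since
\[
(L_{\min}L_{\rm med})^{1/2}\le(L_0L_1L_2)^bL_{\max}^{-1/2+3\varepsilon},
\]
we gain $N^{-1+7\varepsilon}$. This outweighs the Sobolev weights $N^{k-\ell}$ and $N^{1+\ell-k}$.
\end{proof}

\section{The reduced system and the modified energy}\label{s:red}

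As in \cite{GM}, we split off the low frequencies of $n_1$. With $g=P_{\le1}n_1$ and $v=n+iD^{-1}(\partial_tn-g)$, the system becomes
\begin{equation}\label{red}
D_tu=Hu,\qquad\partial_tv=-iD(v+|u|^2)+g,\qquad H=-\Delta+n,\quad n=\operatorname{Re}v.
\end{equation}

\begin{proposition}\label{p:local}
For $(k,\ell)\in\mathcal R$ the system is locally well-posed in $\HH^{k,\ell}$, and the maximal interval of existence is the same as in $\HH^{0,-1/2}$.
\end{proposition}

\begin{proof}
By \eqref{bil}, the usual contraction argument \cite{GTV} applies in $X^{k,b}\times Y^{\ell,b}_1$ with $b=\frac12+\frac\varepsilon2$. The solution lies in the uniqueness class of \cite{BHHT}.

Consider a compact subinterval of the lifespan in $\HH^{0,-1/2}$, and let $(k',\ell')\in\mathcal R$, $k'\le k$, $\ell'\le\ell$. If $v\in Y_1^{\ell',b}$ there, then the linear equation for $u$ can be solved in $X^{k',b}$ in steps of fixed length, so $u\in X^{k',b}$. If $u\in X^{k',b}$, then $v\in Y_1^{\ell',b}$ by Duhamel's formula. We use these two facts alternately along the chain
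\[
(0,-\tfrac12),\ (\tfrac14,-\tfrac12),\ (\tfrac14,0),\ (\tfrac12,0),\ (\tfrac12,\tfrac14),\ (\tfrac34,\tfrac14),\ \dots,
\]
with each point replaced by its componentwise minimum with $(k,\ell)$. These minima belong to $\mathcal R$ and reach $(k,\ell)$ after finitely many steps.
\end{proof}

Let $K$ be large. The two cases of Theorem \ref{main} correspond to the choices
\[
\text{(R)}\quad s=0,\ \ \Lambda=K^2/\log K,\qquad\qquad\text{(G)}\quad s=\tfrac14,\ \ \Lambda=K^{3/2}.
\]
In both cases $K^{3/2}\le\Lambda\le K^2/\log K$. Put
\[
\lambda_N=\min\{N,\Lambda\},\quad\Lambda_N=\max\{N,\Lambda\},\quad m(r)^2=\min\{1,\Lambda/r\},\quad I=m(D),
\]
\[
f(\tau)=\tau\chi\Big(\frac{\tau}{2^{10}K^2}\Big)+\Lambda|\tau|^s\Big(1-\chi\Big(\frac\tau{2^{10}K^2}\Big)\Big).
\]
Then $f(\tau)\ge\Lambda\tau^s$ for $\tau\ge K^2$, and
\begin{equation}\label{symb}
|f^{(j)}(\tau)|\ls_jK^{3/2}|\tau|^{1/4-j}\qquad(|\tau|\ge K^2,\ j\ge0).
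\end{equation}
The modified energy is
\[
\E(t)=\la f(H(t))u(t),u(t)\ra+\tfrac12\|Iv(t)\|^2.
\]

\begin{theorem}\label{t:ac}
There are absolute constants $\eta_0,C_1>0$ with the following property. Let $0<\eta\le\eta_0$, $K\ge K_0(\eta,\|g\|)$ and $T\le1$. Let $(u,v)\in C([0,T];H^\infty)$ be a solution of \eqref{red}, radial in case {\rm(R)}, with $\|u\|\le\|Q\|$ and
\begin{equation}\label{boot}
\|Iv(t)\|^2\le\eta\Lambda,\qquad\E(t)\le\eta\Lambda\qquad(0\le t\le T).
\end{equation}
Then $|\E(T)-\E(0)|\le C_1\eta^{4/3}\Lambda$.
\end{theorem}

These hypotheses remain in force until Theorem \ref{t:ac} has been proved in Section \ref{s:proof}. Implicit constants do not depend on $\eta$, $K$, $T$ or the solution.

We freeze the potential outside $[0,T]$: set $n(t)=n(0)$ for $t<0$ and $n(t)=n(T)$ for $t>T$, and let $u$ solve $D_tu=Hu$ on all of $\R$. Then $\dot n=\partial_tn$ is supported in $[0,T]$, and $\la f(H)u,u\ra\le\eta\Lambda$ for all $t\in\R$. Let $U=\omega(t)u$, where $\omega\in C_0^\infty((-2,3))$ is fixed, real, and equal to $1$ on $[-1,2]$. Since $\dot n=D\operatorname{Im}v+g$ on $(0,T)$,
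\begin{equation}\label{n}
\begin{split}
\|In\|_{\infty,2}+\|I\la D\ra^{-1}\dot n\|_{\infty,2}&\ls(\eta\Lambda)^{1/2},\\
\|P_{\le M}n\|_{\infty,2}+\|P_{\le M}\la D\ra^{-1}\dot n\|_{\infty,2}&\ls(\eta\Lambda_M)^{1/2}.
\end{split}
\end{equation}

\begin{lemma}[Fixed time bounds]\label{l:fixed}
For each $t\in\R$ we have $u=u^\flat+u^\sharp$ with
\begin{equation}\label{split}
\|u^\flat\|\le\|u\|,\qquad\|\nabla u^\flat\|^2+\Lambda\|u^\sharp\|_{H^s}^2\ls\eta\Lambda.
\end{equation}
Both parts are radial if the solution is. If $\|u\|\le\vartheta\|Q\|$ with $\vartheta<1$, then on $[0,T]$
\begin{equation}\label{coer}
\tfrac12(1-\vartheta)\|Iv\|^2\le\E+C_\vartheta.
\end{equation}
\end{lemma}

\begin{proof}
Split $n$ sharply at $|\xi|=\Lambda$. The high part has $\dot H^{-1/2}$ norm at most $\eta^{1/2}$, and $\|D^{1/2}|\varphi|^2\|\ls\|\varphi\|^{1/2}\|\nabla\varphi\|^{3/2}$. For the low part we use Weinstein's inequality $\|\varphi\|_{L^4}^4\le2\|Q\|^{-2}\|\varphi\|^2\|\nabla\varphi\|^2$ \cite{We}. This gives
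\begin{equation}\label{form}
\Big|\int n|\varphi|^2\Big|\le\sqrt2\,\frac{\|\varphi\|}{\|Q\|}\|In\|\|\nabla\varphi\|+C\eta^{1/2}\|\varphi\|^{1/2}\|\nabla\varphi\|^{3/2}.
\end{equation}
Hence $H\ge-\frac12\Delta-C\eta\Lambda$, and $(1-\Delta)^s\ls(H+K^2)^s$ by operator monotonicity. Let $u^\flat=1_{(-\infty,K^2]}(H)u$. Then
\[
\la Hu^\flat,u^\flat\ra+\Lambda\la H^su^\sharp,u^\sharp\ra\le\la f(H)u,u\ra\le\eta\Lambda,
\]
which implies \eqref{split}. Moreover, \eqref{form} yields
\[
\E\ge(1-\vartheta)\big(\|\nabla u^\flat\|^2+\tfrac12\|Iv\|^2\big)-C\|\nabla u^\flat\|^{3/2},
\]
and \eqref{coer} follows.
\end{proof}

By \eqref{symb} and a dyadic decomposition, $f'(\tau)=\int e^{-ih\tau}\kappa(h)\,dh$ with $\|\kappa\|_{L^1}\ls1$. Define
\[
\Gamma_h(w,w')=\int_0^1w(t+\theta h)\overline{w'(t-(1-\theta)h)}\,d\theta,\qquad B(w,w')=\int\Gamma_h(w,w')\kappa(h)\,dh.
\]
Thus $B$ is the bilinear multiplier with symbol $(f(\tau)-f(\tau'))/(\tau-\tau')$, where $\tau,\tau'$ are the temporal frequencies of $w,w'$.

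\begin{lemma}[Energy increment]\label{l:id}
Let
\[
\Phi(w,w')=\iint\big(\dot n\,B(w,w')-(I^2\dot n)\,w\bar w'\big).
\]
Then $|\E(T)-\E(0)-\Phi(U,U)|\ls1+\|g\|\Lambda^{1/2}$.
\end{lemma}

\begin{proof}
From \eqref{red},
\[
\frac d{dt}\,\frac12\|Iv\|^2=-\int(I^2\dot n)|u|^2+\int g(n+|u|^2)
\]
on $(0,T)$, and the last integral is $O(\|g\|\Lambda^{1/2})$. Next,
\[
\frac d{dt}\la u(t+h),u(t)\ra=-i\int(n(t+h)-n(t))\,u(t+h)\overline{u(t)}.
\]
Writing the difference as an integral of $\dot n$ and shifting $t$, we obtain
\[
\iint\dot n\,\Gamma_h(U,U)=\frac ih\int\omega(t+h)\omega(t)\frac d{dt}\la u(t+h),u(t)\ra\,dt.
\]
If $|h|\le1$, the cutoffs equal $1$ on the support of the derivative. As $H$ is frozen outside $[0,T]$ and the mass is conserved, the right side then equals
\[
\Big[\big\la\tfrac ih(e^{-ihH}-1)u,u\big\ra\Big]_{t=0}^{t=T}.
\]
If $|h|>1$, this expression is $O(1)$, and so is the right side after an integration by parts. It remains to integrate against $\kappa$, using $\int\frac ih(e^{-ih\tau}-1)\kappa(h)\,dh=f(\tau)$.
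\end{proof}

\begin{lemma}[Short time bounds]\label{l:short}
For every interval $J\subset\R$ with $|J|\le1/\Lambda$,
\begin{equation}\label{st}
\|u\|_{L^2(J;L^\infty)}\ls\eta^{1/3};\qquad\text{in particular}\quad\|U\|_{2,\infty}\ls\eta^{1/3}\Lambda^{1/2}.
\end{equation}
In case {\rm(G)}, for $J\subset[0,T]$ with $|J|\le1/K$ and $b_0=\frac9{20}$,
\begin{equation}\label{wave}
\|1_JIv\|_{Y^{0,b_0}_{1,K}}\ls K^{b_0-1/2}(\eta\Lambda)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
We may assume that $J=[t_0,t_1]$ lies in $[0,T]$ or outside $(0,T)$. Set
\[
(\tilde u,\tilde v)(t,x)=(\Lambda^{-1/2}u,\Lambda^{-1}v)(t_0+t/\Lambda,\,x/\Lambda^{1/2}),
\]
with $v=n$ in the second case. In the first case $\partial_t\tilde v=-icD(\tilde v+|\tilde u|^2)+\tilde g$, where $c=\Lambda^{-1/2}$ and $\|\tilde g\|\le c$. In the second case this holds with $c=0$ and $\tilde g=0$. By \eqref{boot} and \eqref{split},
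\[
\|\tilde v(0)\|_{H^{-1/2}}+\|\nabla\tilde u^\flat(0)\|+\|\tilde u^\sharp(0)\|_{H^s}\ls\eta^{1/2}.
\]
Both $(s,-\frac12)$ and $(s,2s-\frac12)$ belong to $\mathcal R$. With $b=\frac12+\varepsilon$ and norms restricted to the rescaled interval, \eqref{bil} gives
\begin{align*}
\|\tilde u-e^{it\Delta}\tilde u(0)\|_{X^{s,b}}&\ls\|\tilde v\|_{Y_c^{-1/2,b}}\|\tilde u\|_{X^{s,b}},\\
\|\tilde v-e^{-ictD}\tilde v(0)\|_{Y_c^{2s-1/2,b}}&\ls c\big(1+\|\tilde u\|_{X^{s,b}}^2\big).
\end{align*}
By a continuity argument, the left sides are $O(\eta^{1/2})$ and $O(c)$ respectively.

We have $\|e^{it\Delta}\varphi\|_{L^2([0,1];L^\infty)}\ls\|\varphi\|_{H^s}$. In case (G) this follows from the Strichartz and Sobolev inequalities. In case (R) it is Tao's endpoint estimate for radial $\varphi$ \cite{T}. It transfers to $X^{s,b}$. Hence all of $\tilde u$ except $e^{it\Delta}P_{\le1}\tilde u^\flat(0)$ is $O(\eta^{1/2})$ in $L^2L^\infty$. By the Bernstein and Gagliardo--Nirenberg inequalities in $L^6$, the remaining part is bounded by $C\|\tilde u^\flat\|^{1/3}\|\nabla\tilde u^\flat\|^{2/3}\ls\eta^{1/3}$. The $L^2L^\infty$ norm is scale invariant, so \eqref{st} follows.

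For \eqref{wave}, divide $J$ into $O(K^{1/2})$ intervals $[t',t'']$ of length at most $1/\Lambda$. On each of them let $a(t)=e^{itD}v(t)-e^{it'D}v(t')$. Since $2s-\frac12=0$, the bound $O(c)$ says that $a(t'+\cdot/\Lambda)$ is $O(1)$ in $H^b_tL^2_x$. As $b_0<\frac12$, both $1_{[t',t'']}a$ and $1_{J\cap[t'',\infty)}a(t'')$ are $O(K^{b_0-1/2})$ in the norm $\|(K+|D_t|)^{b_0}\cdot\|_{2,2}$. The function $1_Je^{itD}v$ is the sum of these terms and of $1_J$ times its initial value. Since $K^{1/2}\le(\eta\Lambda)^{1/2}$, this proves \eqref{wave}.
\end{proof}

Let $\rho=1_{[0,T]}(n+|u|^2)$. By \eqref{n}, \eqref{st} and mass conservation, for every interval $J$,
\begin{equation}\label{rho}
\|P_{\le M}\rho\|_{L^2(J;L^2)}\ls\eta^{1/3}(1+\Lambda_M|J|)^{1/2}.
\end{equation}
The distribution $\partial_t\dot n$ equals $\Delta\rho$ plus Dirac masses at $t=0$ and $t=T$. Hence, for any spatial multiplier $q$,
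\begin{equation}\label{hf}
\|\Pi_{>L}q(D)\dot n\|_{2,2}\ls L^{-2}\|q(D)\Delta\rho\|_{2,2}+L^{-1}\|q(D)\dot n\|_{\infty,2}.
\end{equation}

\section{Multilinear estimates}\label{s:mult}

Let $N>K$. We shall see that at temporal frequency $N^2$ the potential is a small perturbation for a time $1/\delta_N$. The parameter $\delta_N$, a weight $W_N$ and a norm $Z_N$ are defined by
\[
\begin{array}{llll}
\text{(R)}&\delta_N=\Lambda_N/N,&W_N=\lambda_N,&\|w\|_{Z_N}=\Lambda_N^{1/4}\|w\|_{S_N}+\delta_N^{1/2}\|w\|_{2,2},\\[3pt]
\text{(G)}&\delta_N=K,&W_N=(K\lambda_N)^{1/2},&\|w\|_{Z_N}=\|w\|_{X_K^{0,1/2}}.
\end{array}
\]
In both cases put $\beta_N=N(\log N/\Lambda_N)^{1/2}$. From $\Lambda\log K\le K^2$ and $\lambda_N\Lambda_N=N\Lambda$ one obtains
\begin{equation}\label{par}
\begin{gathered}
1\le\delta_N\le N,\qquad W_N\le\lambda_N,\qquad W_N\delta_N\le\Lambda N^{2s},\\
\log N\ls\beta_N\ls N^2/\Lambda_N,\qquad\Lambda m(N)^2\beta_N\ls K\lambda_N\le W_N^2.
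\end{gathered}
\end{equation}
Let $\mathcal C_N$ consist of the $L^2$ functions, radial in case (R), with Fourier support in
\[
2^{-10}N^2\le|\tau|\le4N^2,\qquad2^{-10}N\le|\xi|\le8N.
\]
For general $w$ put
\begin{align*}
\|w\|_N&=\inf\big\{\|w_0\|_{Z_N}+\|(N+D)w_1\|_{2,2}:\ w=w_0+w_1,\ w_0\in\mathcal C_N\big\},\\
a_M[w](t)&=\|P_{\le M}w(t)\|_{L^\infty}+M\|P_{>M}w(t)\|.
\end{align*}
By Bernstein's inequality, at each time
\begin{equation}\label{prod}
\|P_{\le M}(F\bar w)\|\ls\|F\|\,a_M[w].
\end{equation}
We call $V$ \emph{admissible} if $V=q(D)\dot n$ with $|q|\ls m^2$. The aim of this section is the following result.

\begin{theorem}\label{t:mult}
For $w\in\mathcal C_N$,
\begin{equation}\label{Z}
\delta_N^{1/2}\|w\|_{2,2}+\beta_N^{-1/2}\|w\|_{2,\infty}\ls\|w\|_{Z_N}\ls\|(D_t+\Delta+i\delta_N)w\|_{Z_N^*}.
\end{equation}
For all $w,w'$, all $M\ge8N$ and all admissible $V$ with spatial frequencies $\ls\Lambda_N$,
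\begin{align}
\|a_M[w]\|_{L^2_t}&\ls(\beta_N+\log M)^{1/2}\|w\|_N,\label{aM}\\
\Big|\iint nw\bar w'\Big|&\ls\eta^{1/2}\|w\|_N\|w'\|_N,\label{A}\\
\Big|\iint Vw\bar w'\Big|&\ls\eta^{1/3}W_N\|w\|_N\|w'\|_N.\label{B}
\end{align}
\end{theorem}

We prove it after two preparatory estimates.

\begin{proposition}[Slowly varying potentials]\label{p:slow}
For $L\ge K$, $M\ls L$ and admissible $V$,
\begin{align*}
\Big|\iint(P_{\le M}n)w\bar w'\Big|&\ls(\eta\Lambda_L)^{1/2}\|w\|_{S_L}\|w'\|_{S_L},\\
\Big|\iint(P_{\le M}V)w\bar w'\Big|&\ls\eta^{1/3}\lambda_L\Lambda_L^{1/2}\|w\|_{S_L}\|w'\|_{S_L}.
\end{align*}
\end{proposition}

\begin{proof}
By H\"older's inequality it suffices to bound the potentials in $L^2_xL^\infty_t(J)$ for $|J|=1/L$. This norm is controlled by the $L^\infty L^2$ norm and by the $L^1(J\cap(0,T);L^2)$ norm of the time derivative. For $n$ we use \eqref{n}. For $V$ we note that $|q|\la\xi\ra\ls\lambda_L$ if $|\xi|\ls L$. Hence $\|P_{\le M}V\|_{\infty,2}\ls\lambda_L(\eta\Lambda_L)^{1/2}$, and by \eqref{rho}
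\[
\int_J\|P_{\le M}q(D)\Delta\rho\|\,dt\ls\lambda_LL\cdot L^{-1/2}\cdot\eta^{1/3}(\Lambda_L/L)^{1/2}.\qedhere
\]
\end{proof}

\begin{proposition}[Radial resolvent estimate]\label{p:res}
Let $1\le\delta\le N$ and $R^\pm_\delta=(D_t+\Delta\pm i\delta)^{-1}$. If $F$ is radial with temporal frequencies $|\tau|\sim N^2$, then
\[
\|R_\delta^\pm F\|_{S_N}\ls\mathcal A\|F\|_{S_N^*},\qquad\mathcal A=N^{-1}(\log N)^{1/2}+(N\delta)^{-1/2}.
\]
\end{proposition}

\begin{proof}
All functions in this proof are radial with $|\tau|\sim N^2$. Let $\zeta^2=\tau\pm i\delta$ with $\operatorname{Im}\zeta>0$. Then $|\zeta|\sim N$ and $\operatorname{Im}\zeta\gs\delta/N$. With respect to $r'dr'$, the kernel of $(\zeta^2+\Delta)^{-1}$ is a constant times $J_0(\zeta\min\{r,r'\})H_0^{(1)}(\zeta\max\{r,r'\})$. By the standard bounds for Bessel functions, it is at most
\[
C\gamma(r)\gamma(r')e^{-c_0\delta|r-r'|/N},\qquad\gamma(r)=\min\{(Nr)^{-1/4},(Nr)^{-1/2}\}.
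\]
This bound is uniform in $\tau$. By Plancherel's theorem it also applies to $R_\delta^\pm$ acting on $L^2_t$-valued functions of $r$.

For $j\ge0$ let $A_j=\{j\le|x|<j+1\}$ and $p_j=(\log N)^{1/2}\la j\ra^{-2}+\la j\ra^{-1/2}$. Let $\varpi=p_j^{1/2}$ on $A_j$. Then
\[
\|\gamma\|_{L^2(A_j)}^2\ls N^{-1},\qquad\|\gamma\|^2_{L^4(A_j)}\ls N^{-1}p_j,\qquad p_j\ls\la j-j'\ra^2p_{j'}.
\]
Schur's test with the vector $(p_j^{1/2})$ gives
\begin{equation}\label{r1}
\|\varpi R_\delta^\pm\varpi G\|_{2,2}\ls N^{-1}\Big(\sup_j\sum_{j'}e^{-c_0\delta|j-j'|/N}p_{j'}\Big)\|G\|_{2,2}\ls\mathcal A\|G\|_{2,2}.
\end{equation}
For $\delta=N$ the kernel decays exponentially in $j-j'$. H\"older's inequality on each annulus and the inclusions $\ell^{4/3}\subset\ell^2\subset\ell^4$ then give
\begin{equation}\label{r2}
\|R_N^+F\|_{L^4_xL^2_t}\ls N^{-1}\min\big\{p_0\|F\|_{L^{4/3}_xL^2_t},\ \|\varpi F\|_{2,2}\big\}.
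\end{equation}
If $w=R_\delta^\pm(F_1+F_2)$ and $|J|=1/N$, then
\[
\phi_Jw=R_N^+\big(\phi_JF_1+\phi_JF_2+i\phi_J'w+i(N\mp\delta)\phi_Jw\big).
\]
We apply \eqref{r2} and square-sum over $J$ to get
\begin{equation}\label{r3}
\|w\|_{S_N}\ls N^{-1}p_0\|F_1\|_{S_N^*}+N^{-1}\|\varpi F_2\|_{2,2}+\|\varpi w\|_{2,2}.
\end{equation}
Note that $N^{-1}p_0\ls\mathcal A$. Taking $F_1=0$, $F_2=\varpi G$ and using \eqref{r1}, we find $\|R_\delta^\pm\varpi G\|_{S_N}\ls\mathcal A\|G\|_{2,2}$ for both signs. By duality, $\|\varpi R_\delta^\pm F\|_{2,2}\ls\mathcal A\|F\|_{S_N^*}$. Now \eqref{r3} with $F_1=F$, $F_2=0$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mult}]
In Steps 1 and 2 we prove \eqref{Z}, and we prove \eqref{A}, \eqref{B} for $w,w'\in\mathcal C_N$ with $Z_N$ norms on the right. For such functions only the frequencies $|\xi|\le16N$ of the potentials contribute.

\emph{Step 1: case {\rm(R)}.} The two trilinear bounds are Proposition \ref{p:slow} with $L=N$. For $\delta=\delta_N$ we have $\mathcal A\ls\Lambda_N^{-1/2}$. Moreover,
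\[
\delta\|R_\delta^\pm F\|_{2,2}^2=\Big|\operatorname{Im}\iint\bar F\,R_\delta^\pm F\Big|\ls\mathcal A\|F\|_{S_N^*}^2.
\]
This bound, its dual, Proposition \ref{p:res} and $\|R_\delta^\pm\|_{L^2\to L^2}\le1/\delta$ give the second inequality in \eqref{Z}.

If $\varphi$ has frequencies $\ls N$, then $|\varphi(x)|^2\ls\int N^2\la N(x-y)\ra^{-3}|\varphi(y)|^2dy$. For radial $\varphi$ we average over the angle of $y$ and obtain
\[
\|\varphi\|_{L^\infty}^2\ls\int N^2\la Ny\ra^{-1}|\varphi(y)|^2dy.
\]
The weight is at most $1$ for $|y|\ge N$, and its $L^2(|y|\le N)$ norm is $O(N(\log N)^{1/2})$. Therefore
\[
\|w\|_{2,\infty}^2\ls N(\log N)^{1/2}\|w\|_{S_N}^2+\|w\|_{2,2}^2\ls\beta_N\|w\|_{Z_N}^2.
\]

\emph{Step 2: case {\rm(G)}.} By Strichartz' estimate on intervals of length $1/L$, a function of modulation $\ls L$ satisfies $\|w\|_{2,16}\ls L^{7/16}\|w\|_{2,2}$. Hence $\|w\|_{2,\infty}^2\ls N^{1/4}\|w\|_{Z_N}^2$, and $N^{1/4}\le\beta_N$. The rest of \eqref{Z} follows from the definition of $Z_N$.

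If $|\tau|\sim N^2$ and $\hat\varphi$ is supported in $\{|\tau-|\xi|^2|\le L\}$, then $\|\varphi\|_{L^4}\ls N^{-1/4}L^{3/8}\|\varphi\|$. For $L\ll N^2$ this is the Stein--Tomas bound $\|\varphi\|_{L^6}\ls N^{-1/3}L^{1/2}\|\varphi\|$ interpolated with $L^2$. For $L\gs N^2$ it follows from Bernstein's inequality. We sum over $L\ge K$ and use Plancherel's theorem in $t$ and Minkowski's inequality. With $|J|=1/K$ this gives
\[
\|w\|_{S_K}^2\ls N^{-1/2}K^{-1/4}\sum_J\|\phi_Jw\|_{Z_N}^2\ls\Lambda^{-1/2}\|w\|^2_{Z_N}.
\]
Since $K\le W_N$, Proposition \ref{p:slow} with $L=K$ takes care of $P_{\le K}n$ and $P_{\le K}V$.

For the higher frequencies, subdivide the intervals $J$ at $0$ and $T$. Inside $[0,T]$ we have $n=\operatorname{Re}v$ and $P_{>K}V=q(D)DP_{>K}\operatorname{Im}v$, and \eqref{wave} holds. Outside, $V=0$ and $1_JIn$ satisfies \eqref{wave} with wave speed $0$. On each interval we apply \eqref{tri} with $\delta=K$ and $b=b_0$, after multiplying $w,w'$ by smooth cutoffs at scale $1/K$ which equal $1$ there. We use $\|\cdot\|_{X_K^{0,b_0}}\le K^{b_0-1/2}\|\cdot\|_{Z_N}$ and sum by Cauchy--Schwarz. The resulting constant is $K^{-1/4}(\eta\Lambda)^{1/2}=(\eta K)^{1/2}$, multiplied by
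\[
\sup_{|\xi|\ge K}\frac{|\xi|^{-1/2}}{m(|\xi|)}\le K^{-1/2}\quad\text{for }n,\qquad
\sup_{|\xi|\ls N}\frac{|q||\xi|^{1/2}}{m(|\xi|)}\ls\lambda_N^{1/2}\quad\text{for }V.
\]
This gives $\eta^{1/2}$ and $\eta^{1/2}W_N$, as required.

\emph{Step 3: general $w,w'$.} Write $w=w_0+w_1$ and $w'=w_0'+w_1'$ as in the definition of the norm. Estimate \eqref{aM} follows from \eqref{Z} and $\|P_{\le M}\varphi\|_{L^\infty}\ls(\log M)^{1/2}\|\varphi\|_{H^1}$. We claim that
\begin{equation}\label{off}
\|(N+D)P_{\le M}(w\bar w'-w_0\bar w_0')\|_{1,2}\ls(\beta_N+\log M)^{1/2}\|w\|_N\|w'\|_N.
\end{equation}
Indeed, $\|(N+D)(w_1\bar w_0')\|\ls\|(N+D)w_1\|\|w_0'\|_{L^\infty}$, and likewise for $w_0\bar w_1'$. For $w_1\bar w_1'$ we use the Leibniz rule and \eqref{prod}, with $F$ the differentiated factor.

By \eqref{n},
\[
\|(N+D)^{-1}n\|_{\infty,2}\ls(\eta\Lambda_N)^{1/2}/N,\qquad\|(N+D)^{-1}V\|_{\infty,2}\ls m(N)(\eta\Lambda)^{1/2}.
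\]
Together with \eqref{off} for $M=N^2$ and \eqref{par}, this proves \eqref{B}, and it proves \eqref{A} for $P_{\le N^2}n$. By \eqref{off}, the rest of $n$ contributes the constant $\sum_{M>N^2}(\eta M)^{1/2}M^{-1}(\beta_N+\log M)^{1/2}\ls\eta^{1/2}$.
\end{proof}

\section{Linear estimates and the proof of Theorem \ref{main}}\label{s:proof}

We derive two bounds from the linear equation
\begin{equation}\label{U}
(D_t+\Delta)U=nU+i\omega'u.
\end{equation}

\begin{lemma}[Elliptic region]\label{l:ell}
There are numbers $z_M$, $M\ge64K$, such that for all $N\le M/64$
\begin{gather*}
\|P_{>M/16}\Pi_{\le N}U\|_{2,2}\ls M^{-2}\Lambda_M^{1/2}z_M,\\
\sup_Mz_M+\Big(\sum_{M\gs\Lambda}z_M^2\Big)^{1/2}\ls\eta^{5/6}\Lambda^{1/2}.
\end{gather*}
\end{lemma}

\begin{proof}
For $M\ge K$ let $\Omega_M=\{M\le|\xi|<2M,\ |\tau|\le|\xi|^2/2\}$ and $y_M=M^2\Lambda_M^{-1/2}\|\hat U\|_{L^2(\Omega_M)}$. The first inequality holds with $z_M=\sum_{L\ge M/16}(M/L)^{3/2}y_L$. It therefore suffices to prove the second one for $y_M$. Since $U\in L^2H^2$, the number $y=\sup y_M$ is finite.

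On $\Omega_M$ the symbol of $D_t+\Delta$ has size $M^2$. In \eqref{U} write $n=P_{\le2^{10}M}n+\sum_{L>2^{10}M}P_Ln$. For the term with $P_Ln$ we use Bernstein's inequality from $L^1_x$ to $L^2_x$, which costs $M$. Only spatial frequencies $\sim L$ of $U$ contribute to this term. The part $\Pi_{\le L/64}U$ then has $L^2L^2$ norm $\ls L^{-2}\Lambda_L^{1/2}y$. The part $\Pi_{>L/64}U$ is bounded in $L^\infty L^2$ and interacts only with the temporal frequencies $\gs L^2$ of $P_Ln$. By \eqref{hf}, these have $L^2L^2$ norm $\ls L^{-2}\Lambda_L^{1/2}$. Consequently,
\begin{align*}
y_M&\ls\Lambda_M^{-1/2}\Big(\|(P_{\le2^{10}M}n)U\|_{2,2}+1+M\sum_{L>M}L^{-2}\big(\eta^{1/2}\Lambda_Ly+\Lambda_L^{1/2}\big)\Big)\\
&\ls\Lambda_M^{-1/2}\big(\|(P_{\le2^{10}M}n)U\|_{2,2}+1\big)+\eta^{1/2}M^{-1}\Lambda_M^{1/2}y.
\end{align*}
As $\Lambda_M\le M^2$, the last term can be absorbed, and \eqref{n}, \eqref{st} give $y\ls\eta^{5/6}\Lambda^{1/2}$. The square sum is estimated by the same inequality, because at each time
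\[
\sum_{M\gs\Lambda}M^{-1}\|P_{\le2^{10}M}n\|^2\ls\Lambda^{-1}\|In\|^2\ls\eta.\qedhere
\]
\end{proof}

Put $u_N=\Pi_NU$ for $N>K$, and $u_K=\Pi_{\le K}U$. With $\tilde P_N=P_{\le4N}-P_{\le N/16}$ let
\[
x_N=\|\tilde P_Nu_N\|_{Z_N}+\|(N+D)(1-\tilde P_N)u_N\|_{2,2}\qquad(N>K).
\]
These numbers are finite, and $\|u_{N'}\|_N\ls x_{N'}$ whenever $N'>K$ and $N/8\le N'\le N$.

\begin{proposition}[Long time estimate]\label{p:long}
We have $\sum_{N>K}W_Nx_N^2\ls\eta\Lambda$.
\end{proposition}

\begin{proof}
By \eqref{U},
\[
F:=(D_t+\Delta+i\delta_N)u_N=i\delta_Nu_N+i\Pi_N(\omega'u)+nu_N+[\Pi_N,n]U.
\]
On the Fourier support of $(1-\tilde P_N)u_N$ we have $|\tau-|\xi|^2|\gs(N+|\xi|)^2$. Together with \eqref{Z}, this shows that $x_N\ls\sup|\iint F\bar w|$, where $w$ ranges over the functions with $\|w\|_N\le1$ and $|\tau|\le4N^2$. In case (R), radial test functions suffice by averaging over rotations.

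Let $\mu_N$ be the $L^2([-2,3]\times\R^2)$ norm of the part of $u$ with $2^{-10}N\le|\xi|\le8N$. Since $\Lambda\le K^{2-2s}$, \eqref{split} gives $\sum_{N>K}N^{2s}\mu_N^2\ls\eta$. By \eqref{Z} and \eqref{A}, the first three terms of $F$ contribute at most a constant times
\[
\delta_N^{1/2}(\mu_N+N^{-1}x_N)+(\mu_N+N^{-1})+\eta^{1/2}x_N.
\]
We claim that the commutator contributes $O(e_N)$, where
\[
e_N=N^{-1}(\Lambda_N\beta_N)^{1/2}\log N.
\]
Granting this, we absorb the terms with $x_N$ and get $x_N\ls\delta_N^{1/2}\mu_N+e_N$. Then \eqref{par} yields
\[
\sum_{N>K}W_Nx_N^2\ls\eta\Lambda+\Lambda\sum_{N>K}\Lambda_N^{-1/2}(\log N)^{5/2}\ls\eta\Lambda.
\]

To prove the claim, write
\[
[\Pi_N,n]U=\int N^2\psi(N^2h)\,n^h\,U(\cdot-h)\,dh,\qquad n^h=n(\cdot-h)-n,
\]
with a fixed Schwartz function $\psi$. By \eqref{n}, $\|P_{\le M}n^h\|_{\infty,2}\ls\min\{1,M|h|\}\Lambda_M^{1/2}$. After integration in $h$ this becomes $\epsilon_M=\min\{1,M/N^2\}\Lambda_M^{1/2}$.

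By \eqref{prod}, \eqref{aM} and $\|U\|_{2,2}\ls1$, the part $P_{\le2^{10}N}n^h$ contributes $O(\epsilon_N\beta_N^{1/2})$. For $P_Mn^h$ with $M>2^{10}N$ there are three terms.
\begin{enumerate}
\item By \eqref{st}, the term with $P_{>M/16}w$ is $\ls\epsilon_M\Lambda^{1/2}M^{-1}$.
\item The term with $P_{\le M/16}w$ and $\Pi_{\le M/64}U$ involves only spatial frequencies $\sim M$ of $U$. By Lemma \ref{l:ell} and \eqref{aM}, it is $\ls\epsilon_M\Lambda^{1/2}M^{-1}(\beta_N+\log M)^{1/2}$.
\item The term with $P_{\le M/16}w$ and $\Pi_{>M/64}U$ involves only temporal frequencies $\gs M^2$ of $P_Mn^h$. By the bound for $\dot n$ in \eqref{n}, it is $\ls M^{-1}\Lambda_M^{1/2}(\beta_N+\log M)^{1/2}$.
\end{enumerate}
Since $\Lambda\le N^2$, we have $\epsilon_M/M\le\min\{N^{-1},M^{-1/2}\}$. Hence the sum over $M$ is $O(e_N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:ac}]
By Lemma \ref{l:id} it suffices to show that $|\Phi(U,U)|\ls\eta^{4/3}\Lambda$. Let $\Phi_M$ be the form $\Phi$ with $P_M\dot n$ in place of $\dot n$, so that
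\[
\Phi(U,U)=\sum_{M\ge1}\sum_{N,N'\ge K}\Phi_M(u_N,u_{N'}).
\]

\emph{Case 1: high wave frequencies, $M>\Lambda/2$ and $N,N'\le M/64$.} For fixed $M$ these terms add up to $\Phi_M(\Pi_{\le M/64}U,\Pi_{\le M/64}U)$. Recall that $B$ is an average of products of time translates against a measure of mass $O(1)$, which does not depend on $M$. In each product one factor has spatial frequency $\gs M$, and we apply Lemma \ref{l:ell} to it. The other factor is bounded pointwise by a translate of the Hardy--Littlewood maximal function $U^*$ of $t\mapsto\|U(t)\|_{L^\infty}$. By \eqref{n}, $\sum_{M>\Lambda/2}M^{-3}\|P_M\dot n(t)\|^2\ls\eta$. The total contribution is therefore at most a constant times
\[
\sup_h\sum_{M>\Lambda/2}z_MM^{-3/2}\big\|\,\|P_M\dot n(t)\|\,U^*(t+h)\big\|_{L^2_t}
\ls\eta^{5/6}\Lambda^{1/2}\cdot\eta^{1/2}\|U\|_{2,\infty}\ls\eta^{5/3}\Lambda.
\]

In the remaining terms we may assume $N'\le N$ by symmetry. Then $M\le\max\{\Lambda/2,32N\}$. If $N\le16K$, the symbol of $B$ and the symbol $m$ both equal $1$ on the relevant supports, so these terms vanish.

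Let $N>16K$ and $w=u_N$. Let $w'$ be either $u_{N'}$ with $N/8\le N'\le N$, or $\Pi_{\le N/16}U$. Then $B(w,w')$ is an average of products of time translates of $w$ and $\bar w'$ against a measure of mass $O((K/N)^{3/2})$. For the first choice of $w'$, this follows from \eqref{symb} after cutting $f$ off to $|\tau|\sim N^2$. For the second, we cut $f$ off to $|\tau|\ls N^2$. Its Fourier transform then has $L^1$ norm $O(K^{3/2}N^{1/2})$, and the localized factor $(\tau-\tau')^{-1}$ contributes $O(N^{-2})$.

Now $(K/N)^{3/2}\ls m(|\xi|)^2$ for $|\xi|\ls\Lambda_N$. It is thus enough to estimate $\iint Vw\bar w'$ for admissible $V$ with frequencies $\ls\Lambda_N$, uniformly over time translates of $w,w'$. Translations change the norms used below by at most a constant, so we suppress them.

\emph{Case 2: comparable temporal frequencies, $w'=u_{N'}$.} By \eqref{B} and Proposition \ref{p:long}, these terms add up to
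\[
O\Big(\eta^{1/3}\sum_{N>16K}\ \sum_{N/8\le N'\le N}W_Nx_Nx_{N'}\Big)=O(\eta^{4/3}\Lambda).
\]

\emph{Case 3: separated temporal frequencies, $w'=\Pi_{\le N/16}U$.} Here $V$ may be replaced by $\Pi_{>N/4}V$. By \eqref{hf}, \eqref{rho}, \eqref{prod} and \eqref{aM},
\[
\|\Pi_{>N/4}P_{\le32N}V\|_{2,2}\ls m(N)\Lambda^{1/2},\qquad\|P_{\le64N}(w\bar w')\|_{2,2}\ls\beta_N^{1/2}x_N.
\]
Moreover, $m(N)^2\beta_N/W_N\le K^{-1/2}(\lambda_N\Lambda_N^{-1}\log N)^{1/2}$, and the sum of this over $N$ is $O(K^{-1/3})$. By Cauchy--Schwarz and Proposition \ref{p:long}, the terms with $M\le32N$ add up to $O(K^{-1/6}\Lambda)$.

Finally let $64N\le M\le\Lambda/2$. By \eqref{hf} and \eqref{rho},
\[
\|\Pi_{>N/4}P_MV\|_{2,2}\ls\frac{M^2}{N^2}d_M,\qquad d_M=\|P_M\rho\|_{2,2}+\frac NM(\eta\Lambda)^{1/2},\qquad\sum_Md_M^2\ls\eta^{2/3}\Lambda.
\]
Since $N^{-2}\le1/\Lambda$, \eqref{st} implies $\|w\|_{\infty,\infty}+\|w'\|_{\infty,\infty}\ls\eta^{1/3}N$. One of the two factors has spatial frequency $\gs M$, so Lemma \ref{l:ell} gives
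\[
\|P_{>M/4}(w\bar w')\|_{2,2}\ls\eta^{7/6}\Lambda NM^{-2}.
\]
There are $O(\log K)$ values of $M$. Hence these terms add up to at most a constant times
\[
\sum_{N>K}\eta^{3/2}\Lambda^{3/2}N^{-1}(\log K)^{1/2}\ls\eta^{3/2}\Lambda,
\]
where we used $\Lambda\log K\le K^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
By time reversal we need only consider $t\ge0$. Suppose that the maximal time of existence $T^*$ is finite. By \cite[Theorem 1.1]{BHHT}, the $\HH^{0,-1/2}$ norm of the solution is then unbounded on $[0,T^*)$.

Regularize the data by $P_{\le2^j}$, $j\ge1$. This preserves $g$ and radial symmetry, and does not increase the mass. By Proposition \ref{p:local} and continuous dependence, on every compact subinterval of $[0,T^*)$ the corresponding solutions are smooth for large $j$ and converge in $\HH^{0,-1/2}$ to the given one. In case (R) they are radial, by uniqueness. Let $\E_j$ be their modified energies. We claim that
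\begin{equation}\label{init}
\liminf_{K\to\infty}\ \limsup_{j\to\infty}\ \Lambda^{-1}\E_j(0)\le0.
\end{equation}
By dominated convergence, $\Lambda^{-1}\|Iv(0)\|^2=\int|\hat v(0)|^2/\max\{\Lambda,|\xi|\}\,d\xi\to0$, and regularization decreases this quantity. It remains to consider the Schr\"odinger part. Since $n_0\in H^{-1/2}$, there is $C_0$ such that $H_0=-\Delta+n_0$ and its regularizations $H_j$ satisfy $H_j+C_0\sim1-\Delta$ as forms, uniformly in $j$. Moreover, $H_j\to H_0$ in the norm resolvent sense.

In case (G) we have $f(\tau)\ls\min\{\tau+C_0,\Lambda(\tau+C_0)^{1/4}\}$ on the spectra. Hence, for each $L$, the Schr\"odinger part of $\E_j(0)$ is at most
\[
C\|P_{\le L}u_0\|_{H^1}^2+C\Lambda\|P_{>L}u_0\|_{H^{1/4}}^2.
\]
Letting $K\to\infty$ and then $L\to\infty$ gives \eqref{init}.

In case (R), $f$ is bounded and continuous on $[-C_0,\infty)$. The Schr\"odinger part of $\E_j(0)$ therefore tends to $\int f\,d\nu$, where $\nu$ is the spectral measure of $u_0$ for $H_0$. We have
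\[
\Lambda^{-1}\int f\,d\nu\le\alpha_K\log K+\nu([K^2,\infty)),\qquad\alpha_K=K^{-2}\int_{[0,2^{11}K^2]}\tau\,d\nu(\tau).
\]
Summing over dyadic $K\ge2$, we find $\sum\alpha_K\ls\nu(\R)<\infty$, whereas $\sum1/\log K=\infty$. Thus $\liminf\alpha_K\log K=0$, which proves \eqref{init}.

Let $\vartheta=\|u_0\|/\|Q\|$ and $\sigma=(1-\vartheta)/8$. Choose $\eta\le\eta_0$ with $C_1(T^*+1)\eta^{1/3}\le\sigma$. By \eqref{init} we can then choose $K\ge K_0(\eta,\|g\|)$ such that $C_\vartheta$, $\|Iv(0)\|^2$ and $\E_j(0)$ are at most $\sigma\eta\Lambda$ for all large $j$. Consider one of these smooth solutions. As long as $t<T^*$ and \eqref{boot} holds, Theorem \ref{t:ac}, applied on consecutive intervals of length at most $1$, and \eqref{coer} give
\[
\E_j(t)\le2\sigma\eta\Lambda,\qquad\|Iv(t)\|^2\le\tfrac34\eta\Lambda.
\]
By continuity, \eqref{boot} persists on the part of $[0,T^*)$ on which this solution exists. Letting $j\to\infty$, we obtain
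\[
\sup_{0\le t<T^*}\big(\|n(t)\|_{H^{-1/2}}+\|\partial_tn(t)\|_{H^{-3/2}}\big)\ls\Lambda^{1/2}+\|g\|.
\]
As the mass is conserved, this is a contradiction.
\end{proof}

Theorem \ref{cor} follows from Theorem \ref{main} and Proposition \ref{p:local}.

\end{document}
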